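\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\M}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Prime Factorization for Thompson's Groups]{Prime Factorization for the Factors of Thompson's Groups and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $II_1$ factors of Thompson's groups $T$ and $V$ are prime, and that their tensor products have unique prime factorization. The factor $L(F)$ is as close to prime as a McDuff factor can be: in every tensor decomposition of it, one side is hyperfinite. More generally, the factor of a product of $n$ Thompson groups splits into at most $n$ nonamenable pieces, so the tensor powers of $L(F)$ are pairwise nonisomorphic. We also show that $L(F)\cong L(D)\cong L(F')$. Hence $L(F)$ and $L(D)$ are inner asymptotically abelian, which answers a question of Haagerup and Picioroaga.
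\end{abstract}
\maketitle

\section{Introduction}
Thompson's groups $F\subset T\subset V$ act on the interval, the circle and the Cantor set by maps which are assembled from finitely many dyadic similarities. Their nontrivial conjugacy classes are infinite, so each of them gives a $II_1$ factor. Jolissaint showed that $L(F)$ is McDuff \cite{Jo1}, while Haagerup and Olesen showed that $L(T)$ and $L(V)$ are full \cite{HO}.

For a long time it was not known whether $L(F)$ is just the hyperfinite factor $R$. This question lies behind the work of Haagerup and Picioroaga \cite{HP}, who tested $F$, its commutator subgroup $F'$ and an intermediate group $D$ against several properties related to amenability. They gave a new proof of Jolissaint's theorem \cite{Jo2} that $L(F')$ is inner asymptotically abelian, and asked whether $L(F)$ and $L(D)$ are asymptotically abelian. It is now known that $F$ is not amenable \cite{OAI,KL}, and Jiang and Wu have proved that $L(F)$ nevertheless contains no free group factor \cite{JW1}. So $L(F)$ is a factor of a new kind, and one would like to know its structure and that of its two relatives.

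A basic question about a $II_1$ factor is how it decomposes as a tensor product. It is called \emph{prime} if it is not the tensor product of two $II_1$ factors. Ge proved primeness for free groups \cite{Ge}, Ozawa for hyperbolic groups \cite{Oz}, and Peterson for groups with positive first $\ell^2$-Betti number \cite{Pe}. Ozawa and Popa obtained the first unique factorization theorem \cite{OP}, and irreducible lattices in products of rank one groups are treated in \cite{DHI}. These results exploit a scarcity of commuting nonamenable subalgebras. Thompson's groups are at the other extreme, since every pair of disjoint open sets supports a copy of $F\times F$.

We prove that $L(T)$ and $L(V)$ are prime, and that $L(F)$ is not a tensor product of two nonamenable factors. These are the cases $n=1$ of Theorem \ref{main}, which concerns arbitrary products of $n$ Thompson groups. In particular $L(F)\not\cong L(F)\ot L(F)$, although each of these factors embeds in the other. On the way we answer the question of \cite{HP} affirmatively. The exactness problem for $F$ \cite{AGS}, also recalled in \cite{HP}, is not settled here, and our proofs do not depend on it.

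The proof turns the abundance of commuting subgroups into a tool. Farley's cocycle \cite{Fa} gives a deformation of the factor. Popa's spectral gap argument \cite{Po2} does not apply to it directly, because the associated bimodule is not weakly coarse. Our main observation is that this bimodule can be realized \emph{inside an ultrapower of the identity bimodule}, by means of generic group elements with small support. In that position its almost central vectors can be controlled. For $F$ we also need to show that every automorphism approximately preserves compactness of supports. We then apply these facts to the automorphism of $M\ot M$ which exchanges two copies of a tensor factor of $M$; this device is used systematically by Isono and Marrakchi \cite{IM}.

The closest earlier work is that of Jolissaint \cite{Jo1} and of Jiang and Wu \cite{JW2} on central sequences and McDuff decompositions of $L(F)$. The auxiliary Lemma \ref{means} and Proposition \ref{iso} belong to that circle of ideas and may overlap with \cite{JW2}.

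Section 2 collects the facts we need about the groups and about von Neumann algebras. Section 3 proves the main result, and Section 4 derives its consequences.

\section{Background}
\subsection{Thompson's Groups}
Our reference is \cite{CFP}. Every nontrivial normal subgroup of $F$ contains $F'$, hence so does every subgroup of finite index. As in \cite{HP}, we realize $F$ as the group of dyadic piecewise linear homeomorphisms of $\mathbb R$ which are integer translations near $\pm\infty$. Then $F'$ consists of the compactly supported elements, and $D$ of those which are the identity near $+\infty$.

We call $F'$, $T$ and $V$ the \emph{basic groups}. They act on $\mathbb R$, $\mathbb R/\mathbb Z$ and $\{0,1\}^{\mathbb N}$. The \emph{standard cells} are, respectively, the intervals $[j2^{-q},(j+1)2^{-q}]$ with $q\ge0$, the arcs of this form with $q\ge1$, and the proper cylinders. Each has a standard parametrization by a model cell $\Omega_0$, which is $[0,1]$ in the first two cases and $\{0,1\}^{\mathbb N}$ in the third. For a basic group $G$ let $X_0$ be the set of standard parametrizations and put
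$$X=\{g\circ x \mid g\in G,\ x\in X_0\}.$$
The elements of $X$ will be called \emph{charts}. The group $G$ acts transitively on $X$, because the standard identification of any two standard cells extends to an element of $G$.

Let $\Lambda$ be the group $F$ in its usual action on $\Omega_0$. For $a\in\Lambda$ and $x\in X$, let $a_x\in G$ be equal to $xax^{-1}$ on the image of $x$ and to the identity elsewhere. These elements form a subgroup $\Lambda_x\cong F$, and
\begin{equation}\label{cov}
ga_xg^{-1}=a_{gx}\qquad(g\in G).
\end{equation}

For $k\ge1$ we define two subgroups of $G$. If $G=F'$, then $G(k)$ consists of the elements supported in $[-k,k]$, and $Z(k)$ of those fixing $[-k,k]$ pointwise. If $G=T$ or $V$, then $G(k)=G$ and $Z(k)=\{1\}$. In all cases $G(k)$ and $Z(k)$ commute and intersect trivially, and $G=\bigcup_kG(k)$.

Farley's cocycle and its length function are
$$b(g)=1_{gX_0}-1_{X_0},\qquad \psi(g)=|gX_0\,\triangle\,X_0|.$$

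\begin{lemma}\label{charts}
Let $G$ be a basic group.\\
i) The function $\psi$ is finite, and $\{g\in G(k)\mid\psi(g)\le C\}$ is finite for all $k$ and $C$. If $g\in G(k)$ and $b(g)(x)\ne0$, then $\Lambda_x\subset G(k)$.\\
ii) If $x\ne x'$ are charts, then $\{a\in\Lambda\mid a_x=a_{x'}\}$ has infinite index in $\Lambda$.\\
iii) If $gx\ne x$, then $g$ has infinitely many conjugates under $\Lambda_x$.
\end{lemma}
\begin{proof}
i) Call $x\in X_0$ bad for $g$ if $gx\notin X_0$. Small cells are not bad, and neither are cells which $g$ fixes pointwise. So $g$ and $g^{-1}$ have finitely many bad cells, and $\psi(g)$ is their total number. For $G=F'$ and $g\in G(k)$ all bad cells lie in $[-k,k]$, which gives the last assertion.

Now start from the largest standard cells (only those in $[-k,k]$ if $G=F'$) and bisect bad cells as long as there are any. After at most $\psi(g)$ bisections we reach a partition which $g$ maps, cell by cell and in the standard way, to another partition into standard cells. There are only finitely many such partitions of a given size.

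ii) Choose a cell $C\subset\Omega_0$ with $x(C)\cap x'(C)=\emptyset$, and an element $a\ne1$ of $[\Lambda,\Lambda]$ supported in $C$. Then $a_x\ne a_{x'}$, so the subgroup does not contain $[\Lambda,\Lambda]$.

iii) Apply ii) with $x'=gx$ and use \eqref{cov}.
\end{proof}

The next lemma is where the nonamenability of $F$ enters the proof of the main theorem. The passage from a mean on trees to a mean on $F$ is well known; see \cite{Mo}.

\begin{lemma}\label{means}
Let $G$ be a basic group. Every conjugation invariant mean $\nu$ on $G$ satisfies $\nu(Z(k))=1$ for all $k$.
\end{lemma}
\begin{proof}
For $T$ and $V$ this says that they are not inner amenable, which is the theorem of \cite{HO}. Let $G=F'$ and $K=[-k,k]$. Denote by $E(g)$ the boundary of the closed support of $g$. It is a finite set, and $E(hgh^{-1})=hE(g)$. The complement of $Z(k)$ is contained in the union of
$$Y_0=\{g\mid K\subset\operatorname{supp}g\}\quad\text{and}\quad Y_1=\{g\mid E(g)\cap K\ne\emptyset\}.$$

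The set $Y_0$ is invariant under conjugation by $G(k)$. We claim that the stabilizers are abelian. An element $g\in Y_0$ has finitely many fixed points in $K$, and an element $h\in G(k)$ commuting with $g$ fixes each of them. Suppose that the right derivative of $h$ is $1$ at all these points. Let $(s,s')$ be a component of $\{t\mid g(t)\ne t\}$ which meets $K$. Either $s\in K$ or $s<-k$, and in both cases $h$ is the identity immediately to the right of $s$. Conjugating by powers of $g$, we see that $h$ is the identity on $(s,s')$. Thus $h=1$, and the derivatives embed the stabilizer in an abelian group. As $G(k)$ is nonamenable, it follows that $\nu(Y_0)=0$.

Suppose that $\nu(Y_1)>0$. The group $F'$ is transitive on nondegenerate compact intervals $J$ with dyadic endpoints, so $\nu\{g\mid E(g)\cap J\ne\emptyset\}=\nu(Y_1)$ for all of them. Condition on the event $E(g)\cap[0,1]\ne\emptyset$. We obtain a $\Lambda$-invariant mean on finite sets $E\subset[0,1]$, under which $E$ meets any given subinterval with probability $1$.

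Let $\Pi(E)$ be the partition of $[0,1]$ obtained by bisecting cells as long as their interiors contain at least two points of $E$. Let $f\in\Lambda$, and fix a partition into standard cells which $f$ maps affinely to standard cells. With probability $1$ each of its cells has two points of $E$ in its interior, and then $\Pi(fE)=f\Pi(E)$. Fix one reference partition of each size, and let $\sigma(E)\in\Lambda$ carry the appropriate reference partition to $\Pi(E)$. Then $\sigma(fE)=f\sigma(E)$ with probability $1$. This gives a left invariant mean on $\Lambda\cong F$, contrary to \cite{OAI}.
\end{proof}

\subsection{Group von Neumann Algebras}
We write $u_g$ for the canonical unitaries of $L(\Gamma)$, $\tau$ for the trace, and $y=\sum_gy(g)u_g$ for Fourier expansions. For a von Neumann subalgebra $A\subset M$ we denote by $E_A$ the conditional expectation, by $e_A$ the projection onto $L^2(A)$, and by $(\langle M,e_A\rangle,\Tr)$ the basic construction. A $II_1$ factor $M$ is \emph{inner asymptotically abelian} if there are unitaries $v_j\in M$ with $\|[v_jyv_j^*,z]\|_2\to0$ for all $y,z\in M$. We use the following results. The first may serve as the definition of Popa's relation $N\prec A$.

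\begin{theorem}\label{known}
Let $M$ be a $II_1$ factor with separable predual.\\
1) \cite{Po1} For von Neumann subalgebras $N,A\subset M$, the following are equivalent: $N\not\prec A$; no nonzero vector of $L^2\langle M,e_A\rangle$ commutes with $N$; $L^2(M)$ contains no nonzero $N$-$A$-subbimodule of finite dimension over $A$; there are unitaries $v_j\in N$ with $\|E_A(yv_jz)\|_2\to0$ for all $y,z\in M$.\\
2) \cite[Proposition 12]{OP} Suppose that $M=M_1\ot M_2=P\ot Q$ with all four factors of type $II_1$, and that $P\prec M_1$. Then $uPu^*\subset M_1^t$ for some unitary $u$ and some decomposition $M=M_1^t\ot M_2^{1/t}$, $t>0$.\\
3) \cite{Co2} If $M$ acts normally on a Hilbert space $\mathcal K$ and $B(\mathcal K)$ has an $M$-central state, then $M$ is amenable, and $M\cong R$. If $M$ is full, there are unitaries $s_1,\dots,s_p\in M$ and $C>0$ with $\|y-\tau(y)\|_2^2\le C\sum_i\|[y,s_i]\|_2^2$ for all $y\in M$.\\
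4) \cite[Theorem 2]{Co1} Suppose that $M\cong M\ot R$. Any two approximately inner automorphisms of $M$, neither of which has a nonzero power acting trivially on central sequences, are outer conjugate.
\end{theorem}

Every countable group $H$ has a mean $\mm$ such that
$$\mm_h\langle\pi(h)\xi,\eta\rangle=\langle P_\pi\xi,\eta\rangle$$
for every unitary representation $\pi$, where $P_\pi$ is the projection onto the invariant vectors. Indeed, take a cluster point of the convolution powers of a symmetric probability measure with full support and mass at least $1/2$ at the identity. This mean is translation invariant on uniform limits of matrix coefficients. It vanishes on cosets of subgroups of infinite index, as one sees from the quasi-regular representations.

\section{Main result}
We begin with several preparatory statements. The first allows us to replace $F$ by the basic group $F'$. Its proof combines the central sequences found by Jolissaint \cite{Jo1} with Connes' classification of automorphisms.

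\begin{proposition}\label{iso}
$L(F)\cong L(D)\cong L(F')$.
\end{proposition}
\begin{proof}
Let $(K,H)$ be $(D,F)$ or $(F',D)$. Then $H=K\rtimes\langle s\rangle$, where $s(t)=t+1$ near $+\infty$ in the first case and near $-\infty$ in the second. Let $\beta$ be the automorphism of $L(K)$ induced by $s$. On the union of the supports of any finite subset of $K$, the map $s$ agrees with an element of $K$. So $\beta$ is approximately inner.

Let $x_j$ be the standard chart of $[j,j+1]$, where $j\to+\infty$ in the first case and $j\to-\infty$ in the second. For $a\in\Lambda\setminus\{1\}$, the unitaries $u_{a_{x_j}}$ form a central sequence of $L(K)$, which every nonzero power of $\beta$ eventually moves by $\sqrt2$. These sequences do not all commute, so $L(K)\cong L(K)\ot R$ by McDuff's theorem. By Theorem \ref{known}(4), $\beta$ is outer conjugate to $\mathrm{id}\otimes\gamma$ on $L(K)\ot R$, where $\gamma$ is the Bernoulli shift of $R$. Therefore
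$$L(H)=L(K)\rtimes_\beta\mathbb Z\cong L(K)\ot(R\rtimes_\gamma\mathbb Z)\cong L(K)\ot R\cong L(K).\qedhere$$
\end{proof}

Until the end of Proposition \ref{key}, $\Gamma=\prod_cG_c$ is a finite product of basic groups and $\M=L(\Gamma)$. This is a $II_1$ factor by Lemma \ref{charts}(iii). We define $\Gamma(k)$ and $Z(k)$ coordinatewise and put $\M(k)=L(\Gamma(k))$. Whenever we write $\Gamma=\Gamma_1\times\Gamma_2$, we mean a partition of the coordinates, and $\Gamma_i(k)$, $Z_i(k)$ are the corresponding subgroups. An automorphism of $\M$ is also viewed as a unitary operator on $L^2(\M)=\ell^2(\Gamma)$.

\begin{lemma}\label{gap}
Let $\Gamma=\Gamma_1\times\Gamma_2$, $k\ge1$ and $\varepsilon>0$. There are a finite set $S\subset\Gamma_2$ and $\kappa>0$ such that every $\eta\in\ell^2(\Gamma)$ with $\|\eta\|\le1$ and $\max_{s\in S}\|[u_s,\eta]\|<\kappa$ is within $\varepsilon$ of $\ell^2(\Gamma_1\times Z_2(k))$.
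\end{lemma}
\begin{proof}
Otherwise there are vectors $\eta_j$ in the unit ball which asymptotically commute with $\Gamma_2$, while $|\eta_j|^2$ has mass at least $\varepsilon^2$ outside $\Gamma_1\times Z_2(k)$. Take a cluster point of $|\eta_j|^2$ in $\ell^\infty(\Gamma)^*$, normalize it, and project it to a suitable coordinate of $\Gamma_2$. The resulting mean contradicts Lemma \ref{means}.
\end{proof}

The next lemma says that automorphisms almost preserve compactness of supports. We need it for unbounded vectors, which explains its form.

\begin{lemma}\label{local}
Let $\beta\in\operatorname{Aut}(\M)$, $k\ge1$ and $\varepsilon>0$. There are $l\ge1$ and a positive $r\in\M$ with $\tau(r)\le\varepsilon^2$ such that
$$\dist\big(\eta,\beta L^2(\M(l))\big)^2\le\langle r\eta,\eta\rangle+\langle\eta r,\eta\rangle\qquad\text{for all }\eta\in L^2(\M(k)).$$
\end{lemma}
\begin{proof}
Put $d_z=\beta(u_z)-E_{L(Z(k))}(\beta(u_z))$. For any choice of $z_l\in Z(l)$, the sequence $(u_{z_l})_l$ is central, and so is its image under $\beta$. By Lemma \ref{gap} with $\Gamma_2=\Gamma$, we get $\|d_{z_l}\|_2\to0$. We can therefore fix $l$ such that $\|d_z\|_2\le\varepsilon/2$ for all $z\in Z(l)$.

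A vector $\eta\in L^2(\M(k))$ commutes with $L(Z(k))$. Hence
$$\|\beta(u_z)\eta\beta(u_z)^*-\eta\|^2=\|d_z\eta-\eta d_z\|^2\le2\langle d_z^*d_z\eta,\eta\rangle+2\langle\eta d_zd_z^*,\eta\rangle.$$
Apply the mean $\mm$ of $Z(l)$, and let $r$ be the weak mean of $d_z^*d_z+d_zd_z^*$. The left side becomes twice the squared distance from $\eta$ to the vectors commuting with $\beta(L(Z(l)))$. By Lemma \ref{charts}(iii), each $g\notin\Gamma(l)$ has infinitely many $Z(l)$-conjugates. So these vectors form the space $\beta L^2(\M(l))$.
\end{proof}

Now fix a coordinate $c$. Let $X$ be the set of charts of $G_c$, on which $\Gamma$ acts through $G_c$. The algebras $L(\Lambda_x)$, $x\in X$, are unitarily conjugate, and we write $N_c$ for any one of them. Put $Y=\bigsqcup_{q\ge1}X^q$. The space $\mathcal H=\ell^2(Y\times\Gamma)$ is a normal $\M$-bimodule under
$$u_g\,\delta_{(y,h)}\,u_{g'}=\delta_{(gy,\,ghg')}.$$
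Let $\mathcal H(l)$ be the closed span of those $\delta_{(y,h)}$ for which $h\in\Gamma(l)$ and $\Lambda_x\subset\Gamma(l)$ for every entry $x$ of $y$. A subscript $\omega$ denotes the Hilbert space ultrapower along a fixed free ultrafilter. Bounded operators act on it termwise.

\begin{lemma}\label{embed}
Let $A\subset\M$ be a von Neumann subalgebra with $N_c\not\prec A$. There is an $\M$-bimodular isometry $W:\mathcal H\to L^2(\M)_\omega$ such that $e_AW=0$ and $W\mathcal H(l)\subset L^2(\M(l))_\omega$ for all $l$.
\end{lemma}
\begin{proof}
Given $a^1,a^2,\ldots\in\Lambda$, define
$$w(y)=a^1_{x_1}a^2_{x_2}\cdots a^q_{x_q}\qquad\text{for }y=(x_1,\dots,x_q).$$
By \eqref{cov}, $w(gy)=gw(y)g^{-1}$. Let $\Phi\subset Y\times\Gamma$ be finite and let $\delta>0$. We claim that the $a^i$ can be chosen so that $(y,h)\mapsto w(y)h$ is injective on $\Phi$ and $\|E_A(u_{w(y)h})\|_2^2<\delta$ for $(y,h)\in\Phi$.

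Let $p$ be the greatest length occurring in $\Phi$. We set $a^i=1$ for $i>p$ and choose $a^p,\dots,a^1$ in this order. At step $i$, consider all $(y,h),(y',h')\in\Phi$ such that $y$ and $y'$ first differ at place $i$; one of them may have length $i-1$. After the common initial factors are cancelled, the equation $w(y)h=w(y')h'$ for the unknown $a=a^i$ reads
$$a_x=a_{x'}g\quad\text{with }x\ne x',\qquad\text{or}\qquad a_x=g,$$
where $g\in\Gamma$ is already determined. The second equation has at most one solution. Two solutions $a,\tilde a$ of the first satisfy $(a\tilde a^{-1})_x=(a\tilde a^{-1})_{x'}$. By Lemma \ref{charts}(ii), the values of $a^i$ which must be avoided lie in finitely many cosets of subgroups of infinite index. They form a set of mean zero, so we can avoid them. This secures injectivity.

At the last step we have $w(y)h=a_xg$ with $a=a^1$, where $x$ and $g$ are already determined. The function
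$$a\longmapsto\|E_A(u_{a_x}u_g)\|_2^2=\Tr\big(u_{a_x}(u_ge_Au_g^*)u_{a_x}^*\,e_A\big)$$
is a coefficient of the conjugation representation of $\Lambda_x$ on $L^2\langle\M,e_A\rangle$. Its mean is zero by Theorem \ref{known}(1). So it is less than $\delta$ outside a set of mean zero, and the claim follows.

Apply the claim with $\Phi_j\uparrow Y\times\Gamma$ and $\delta=1/j$ to get maps $w_j$. Put $W\delta_{(y,h)}=(u_{w_j(y)h})_j$. These vectors are orthonormal and are annihilated by $e_A$. So $W$ is an isometry with $e_AW=0$, and it maps $\mathcal H(l)$ as required. It intertwines the left and right multiplications by group elements. Since $W\delta_{(y,h)}$ is a sequence of unitaries, multiplying it on either side by $z\in\M$ gives a vector of norm $\|z\|_2$. The same is true of $\delta_{(y,h)}$. Approximating $z$ in $\|\cdot\|_2$ by elements of $\mathbb C[\Gamma]$, we conclude that $W$ is $\M$-bimodular.
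\end{proof}

\begin{definition}
A subset of $\M$ is \emph{tight in the coordinate $c$} if for every $\varepsilon>0$ there is a finite set $\Phi\subset G_c$ such that $\sum_{g_c\notin\Phi}|y(g)|^2\le\varepsilon$ for all $y$ in the subset.
\end{definition}

\begin{proposition}\label{key}
Let $\Gamma=\Gamma_1\times\Gamma_2$, $\theta\in\operatorname{Aut}(\M)$ and $A=\theta(L(\Gamma_1))$. If $N_c\not\prec A$, then for every $k$ the unit ball of $A(k)=\theta(L(\Gamma_1(k)))$ is tight in the coordinate $c$.
\end{proposition}
\begin{proof}
We first construct the deformation. Let $(\epsilon_x)_{x\in X}$ be independent uniform random signs, and let $\widetilde\M=L^\infty(\{\pm1\}^X)\rtimes\Gamma$. By the cocycle identity for $b$, the formula
$$\alpha_t(u_g)=\exp\Big(it\sum_xb(g_c)(x)\,\epsilon_x\Big)u_g$$
defines a trace preserving $*$-homomorphism $\M\to\widetilde\M$. As $t\to0$, it tends to the inclusion pointwise in $\|\cdot\|_2$. Put $\Delta_t(y)=\alpha_t(y)-E_\M(\alpha_t(y))$. Then $\|\Delta_t(y)\|\le2\|y\|$ and
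\begin{equation}\label{norm}
\|\Delta_t(y)\|_2^2=\sum_g|y(g)|^2\big(1-(\cos t)^{2\psi(g_c)}\big)\le\|y\|_2^2.
\end{equation}
If $s\in\M$ commutes with a contraction $y\in\M$, then $[s,\alpha_t(y)]=[s-\alpha_t(s),\alpha_t(y)]$, and so
\begin{equation}\label{comm}
\|[s,\Delta_t(y)]\|_2\le2\|s-\alpha_t(s)\|_2.
\end{equation}

The space $L^2(\widetilde\M)\ominus L^2(\M)$ has the orthonormal basis $(\prod_{x\in E}\epsilon_x)u_h$, where $E\subset X$ is finite and nonempty and $h\in\Gamma$. Send this vector to $(|E|!)^{-1/2}\sum\delta_{(y,h)}$, the sum being over all orderings $y$ of $E$. This is a bimodular isometry into $\mathcal H$, and we regard $\Delta_t$ as taking values there. By Lemma \ref{charts}(i), $\Delta_t(\M(l))\subset\mathcal H(l)$.

Fix $k$ and $\varepsilon>0$. We make three choices in turn.

First, by Lemma \ref{local} for $\theta^{-1}$, there is $l$ such that
$$\|y-E_{\M(l)}(y)\|_2\le\varepsilon\qquad\text{for every contraction }y\in A(k).$$

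Second, by Lemma \ref{local} for $\theta$, there are $m$ and a positive $r\in\M$ with $\tau(r)\le\varepsilon^2$ such that the projection $e$ onto $\theta\ell^2(\Gamma(m))$ satisfies
\begin{equation}\label{I}
\|(1-e)\eta\|^2\le\langle r\eta,\eta\rangle+\langle\eta r,\eta\rangle\qquad\text{for }\eta\in L^2(\M(l)).
\end{equation}

Third, let $f$ be the projection onto $\theta\ell^2(\Gamma_1\times Z_2(m))$. By Lemma \ref{gap} there are a finite set $S\subset\theta(L(\Gamma_2))$ and $\kappa>0$ such that
\begin{equation}\label{II}
\|(1-f)\eta\|\le\varepsilon\qquad\text{whenever }\|\eta\|\le1\text{ and }\max_{s\in S}\|[s,\eta]\|<\kappa.
\end{equation}
Fix $t\in(0,1)$ with $2\|s-\alpha_t(s)\|_2<\kappa$ for all $s\in S$.

Both \eqref{I} and \eqref{II} pass to the ultrapower. Moreover, $ef$ is the projection onto $\theta\ell^2(\Gamma_1(m))$, because $\Gamma_2(m)\cap Z_2(m)=\{1\}$. In particular $ef\le e_A$.

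Let $y\in A(k)$ be a contraction and $y'=E_{\M(l)}(y)$. With $W$ from Lemma \ref{embed}, put $\eta=W\Delta_t(y)$ and $\eta'=W\Delta_t(y')$. Then $\|\eta-\eta'\|\le\varepsilon$ and $\eta'\in L^2(\M(l))_\omega$. Since $W$ is a bimodular isometry and $\|\Delta_t(y')\|\le2$, each of $\langle r\eta',\eta'\rangle$ and $\langle\eta'r,\eta'\rangle$ is at most $4\tau(r)$. So \eqref{I} gives
$$\|(1-e)\eta\|\le\varepsilon+\sqrt8\,\varepsilon\le4\varepsilon.$$
The set $S$ commutes with $y$, so \eqref{comm} and \eqref{II} give $\|(1-f)\eta\|\le\varepsilon$. Finally $ef\eta=0$, since $e_AW=0$. Therefore
$$\|\Delta_t(y)\|_2=\|\eta\|=\|(1-e)\eta+e(1-f)\eta\|\le5\varepsilon.$$

The set $\Phi=\{h\in G_c(l)\mid(\cos t)^{2\psi(h)}>1/2\}$ is finite by Lemma \ref{charts}(i), and it does not depend on $y$. By \eqref{norm},
$$\sum_{g_c\notin\Phi}|y(g)|^2\le2\|\Delta_t(y)\|_2^2+\|y-y'\|_2^2\le51\varepsilon^2.\qedhere$$
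\end{proof}

The last preparation is a standard argument; compare \cite[Section 2]{DHI}.

\begin{lemma}\label{once}
Let $M$ be the factor of a finite product of basic groups, let $M=P\ot Q$, and let $c$ be a coordinate. Then $N_c\prec P$ and $N_c\prec Q$ cannot both hold.
\end{lemma}
\begin{proof}
Write $N=N_c=L(\Lambda_x)$. The algebra $\widehat N=N\vee(N'\cap M)$ contains the other coordinate groups. It also contains $\Lambda_{x'}$ whenever $x'$ is the restriction of $x$ to a subcell, or has image disjoint from that of $x$. By Lemma \ref{charts}(iii), $\widehat N'\cap M=\mathbb C$.

Suppose that $N\prec P$. The $N$-$P$-subbimodules of $L^2(M)$ of finite dimension over $P$ span a nonzero closed subspace. It is invariant under $\widehat N$ on the left and under $P$ and $Q$ on the right. So it equals $zL^2(M)$ for a projection $z\in\widehat N'\cap M$, and $z=1$. Given $\varepsilon>0$, we can thus find a projection of finite trace
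$$p\in N'\cap\langle M,e_P\rangle,\qquad\text{where }\langle M,e_P\rangle=P\ot B(L^2(Q)),$$
such that $\|p\hat1-\hat1\|\le\varepsilon$. Then $\|p\hat v-\hat v\|\le\varepsilon$ for all unitaries $v\in N$. Choose a finite rank projection $\pi$ on $L^2(Q)$ with $\|p-(1\otimes\pi)p\|_{2,\Tr}\le\varepsilon$. For $d\in\langle M,e_P\rangle$ we have $\|d\hat v\|=\|dve_P\|_{2,\Tr}\le\|d\|_{2,\Tr}$. Hence every unitary of $N$ is within $2\varepsilon$ of the range of $1\otimes\pi$.

If also $N\prec Q$, we get in the same way a finite rank projection $\pi'$ on $L^2(P)$. All unitaries of $N$ are then within $4\varepsilon$ of the finite dimensional range of $\pi'\otimes\pi$. For $\varepsilon<1/4$ this is impossible, since $N$ is diffuse.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $G=G_1\times\cdots\times G_n$, where each $G_i$ is $F$, $T$ or $V$, and let $n_0$ be the number of indices with $G_i\ne F$. Let
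$$L(G)=P_1\ot\cdots\ot P_m$$
be any decomposition into $II_1$ factors.\\
{\bf i)} At most $n$ of the $P_j$ are nonamenable.\\
{\bf ii)} At most $n_0$ of the $P_j$ are full.\\
{\bf iii)} Suppose that $n_0=n$ and $m=2$. Then there are a partition $\{1,\dots,n\}=I\sqcup J$ into nonempty sets, a decomposition $L(G)=L(G_I)^t\ot L(G_J)^{1/t}$ with $t>0$, and a unitary $u\in L(G)$ such that
$$uP_1u^*=L(G_I)^t,\qquad uP_2u^*=L(G_J)^{1/t}.$$
Here $G_I=\prod_{i\in I}G_i$.
\end{theorem}
\begin{proof}
By Proposition \ref{iso} we may replace each $F$ by $F'$. Put $M=L(G)$, and consider first any decomposition $M=P\ot Q$. Let $\Gamma=G\times G$, so that $\M=M\ot M$. Let $\theta$ be the automorphism of $\M$ which exchanges the two copies of $Q$:
$$\theta(pq\otimes p'q')=pq'\otimes p'q\qquad(p,p'\in P,\ q,q'\in Q).$$
Then $A=\theta(M\otimes1)$ is the subalgebra $P\ot Q$ of $M\ot M$. If unitaries $v_j\in N_i$ witness $N_i\not\prec P$ as in Theorem \ref{known}(1), then the $v_j\otimes1$ witness $N_i\otimes1\not\prec A$. Proposition \ref{key} therefore yields:

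\medskip
\noindent$(*)$ \emph{If $N_i\not\prec P$, then for every $k$ the unit ball of $\theta(L(G(k))\otimes1)$ is tight in the $i$-th coordinate of the first copy of $G$.}
\medskip

{\bf i)} We claim that if $N_i\not\prec P$ for all $i$, then $P$ is amenable. Let $e=e_{1\otimes M}$ and $\mathcal B=\langle\M,e\rangle=B(L^2(M))\ot M$. For $g\in G$ put $v_g=\theta(u_g\otimes1)$ and define a state on $\mathcal B$ by
$$\varphi_g(d)=\langle d\hat v_g,\hat v_g\rangle=\Tr(d\,v_gev_g^*).$$
It restricts to $\tau$ on $\M$, and $\varphi_{hg}(d)=\varphi_g(v_h^*dv_h)$.

Fix $k$ and $\varepsilon>0$. By $(*)$ there is a finite set $\Phi\subset G$ such that the projection $\pi\in\mathcal B$ onto $\ell^2(\Phi\times G)$ satisfies $\varphi_g(1-\pi)\le\varepsilon$ for all $g\in G(k)$. So $|\varphi_g(d)-\varphi_g(\pi d\pi)|\le2\sqrt\varepsilon\,\|d\|$. As $\Tr(\pi)<\infty$, the function $g\mapsto\varphi_g(\pi d\pi)$ is a coefficient of a unitary representation of $G(k)$ on $L^2(\mathcal B,\Tr)$. Thus $g\mapsto\varphi_g(d)$ is a uniform limit of coefficients.

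It follows that $\mm_{g\in G(k)}\varphi_g$ is a state on $\mathcal B$ which extends $\tau$ and is invariant under conjugation by $v_h$ for all $h\in G(k)$. A cluster point $\varphi$ of these states as $k\to\infty$ is invariant under all $v_h$, $h\in G$. Since $\varphi$ extends $\tau$, the Cauchy--Schwarz inequality shows that $\varphi$ is $A$-central. But $P\otimes1\subset A$, so $d\mapsto\varphi(d\otimes1)$ is a $P$-central state on $B(L^2(M))$. This proves the claim.

So for each nonamenable $P_j$ there is an index $i$ with $N_i\prec P_j$. By Lemma \ref{once}, no index serves for two different values of $j$. This proves i).

{\bf ii)} Full $II_1$ factors are nonamenable. By the proof of i), it suffices to show that $N_i\not\prec P$ when $P$ is full and $G_i=F'$. Take $s_1,\dots,s_p\in P$ and $C$ as in Theorem \ref{known}(3). Expanding in an orthonormal basis of $L^2(Q)$, we get
$$\|y-E_Q(y)\|_2^2\le C\sum_q\|[y,s_q]\|_2^2\qquad(y\in M).$$
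Let $x_j$ be the standard chart of $[j,j+1]$ in the coordinate $i$. Any given element of $G$ commutes with $\Lambda_{x_j}$ for large $j$. So the right side tends to $0$ uniformly on the unit ball of $L(\Lambda_{x_j})$. For large $j$, all unitaries $v\in L(\Lambda_{x_j})$ therefore satisfy $\|E_Q(v)\|_2\ge1/2$. Hence $N_i\prec Q$, and Lemma \ref{once} gives $N_i\not\prec P$.

{\bf iii)} Write $P=P_1$ and $Q=P_2$. Let $I=\{i\mid N_i\prec P\}$ and let $J$ be its complement. Now $G(k)=G$, and $\theta$ fixes $P\otimes1$. By $(*)$, the unit ball of $P$ is tight in every coordinate in $J$. So there is a finite set $\Phi\subset G_J$ with
$$\sum_{g\in\Phi}\|E_{L(G_I)}(u_g^*v)\|_2^2\ge1/2$$
for all unitaries $v\in P$. Thus $P\prec L(G_I)$. For $i\in I$ we have $N_i\not\prec Q$ by Lemma \ref{once}, so in the same way $Q\prec L(G_J)$. Since $P$ and $Q$ are diffuse, $I$ and $J$ are nonempty.

By Theorem \ref{known}(2), after a unitary conjugation we have $P\subset M_1$, where $M=M_1\ot M_2$, $M_1=L(G_I)^t$ and $M_2=L(G_J)^{1/t}$. Put $P_0=P'\cap M_1$. Then $Q=P_0\ot M_2$, so $P_0$ is a factor and $M_1=P\ot P_0$. The relation $Q\prec L(G_J)$ is unaffected by the amplification, so $Q\prec M_2$. If $P_0$ were diffuse, unitaries of $P_0$ tending weakly to $0$ would contradict this. Hence $P_0$ is a matrix algebra $M_d(\mathbb C)$. Moving it to the second factor replaces $t$ by $t/d$ and finishes the proof.
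\end{proof}

\section{Applications}

\begin{theorem}
The factors $L(T)$ and $L(V)$ are prime. If $G_1,\dots,G_n\in\{T,V\}$ and $L(G_1)\ot\cdots\ot L(G_n)=P_1\ot\cdots\ot P_m$ with prime $II_1$ factors $P_j$, then $m=n$ and, after reordering, $P_i$ is isomorphic to an amplification of $L(G_i)$.
\end{theorem}
\begin{proof}
A set with one element has no partition into two nonempty sets, so primeness follows from Theorem \ref{main}(iii). In general, apply that statement to $P_1$ and its commutant. As $P_1$ is prime, $I$ has one element. Absorb the amplification of $L(G_J)$ in $P_2$ and use induction.
\end{proof}

It follows that neither $C_r^*(T)$ nor $C_r^*(V)$ is a tensor product of two infinite dimensional $C^*$-algebras. Indeed, the weak closures of the two algebras would be commuting $II_1$ factors generating $L(T)$ or $L(V)$.

\begin{theorem}
The factors $L(F)$ and $L(D)$ are inner asymptotically abelian. In any decomposition $L(F)=P\ot Q$ into $II_1$ factors, exactly one of $P$ and $Q$ is isomorphic to $R$, and neither is full.
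\end{theorem}
\begin{proof}
The factor $L(F')$ is inner asymptotically abelian \cite{Jo2,HP}, so the first assertion follows from Proposition \ref{iso}. For the second use Theorem \ref{main} with $n=1$ and $n_0=0$. The two factors cannot both be amenable, because $F$ is not.
\end{proof}

Sakai's standard examples of asymptotically abelian factors are the infinite tensor powers of finite factors \cite{Sa}. The theorem shows that $L(F)$ is not one of them, since a nonamenable infinite tensor power splits into two nonamenable factors.

\begin{theorem}
The isomorphism class of $L(F^a\times T^b\times V^c)$, even up to amplification, determines $a$ and $b+c$. In particular the factors $L(F^a)$, $a\ge1$, are pairwise nonisomorphic, although they are all inner asymptotically abelian and each embeds in all the others.
\end{theorem}
\begin{proof}
By Theorem \ref{main}, the largest number of nonamenable factors in a tensor decomposition is $a+b+c$, and the largest number of full factors is $b+c$. Both bounds are attained by the obvious decomposition, and both numbers are unchanged by amplification. Inner asymptotic abelianness passes to finite tensor products, and $F^a$ embeds in $F$.
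\end{proof}

\begin{thebibliography}{CFP}
\bibitem[AGS]{AGS} G. Arzhantseva, V. Guba and M. Sapir, \emph{Metrics on diagram groups and uniform embeddings in a Hilbert space}, Comment. Math. Helv. 81 (2006).
\bibitem[CFP]{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).
\bibitem[Co1]{Co1} A. Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. 8 (1975).
\bibitem[Co2]{Co2} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
\bibitem[DHI]{DHI} D. Drimbe, D. Hoff and A. Ioana, \emph{Prime $II_1$ factors arising from irreducible lattices in products of rank one simple Lie groups}, J. Reine Angew. Math. 757 (2019).
\bibitem[Fa]{Fa} D. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003), no. 45.
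\bibitem[Ge]{Ge} L. Ge, \emph{Applications of free entropy to finite von Neumann algebras II}, Ann. of Math. 147 (1998).
\bibitem[HO]{HO} U. Haagerup and K. K. Olesen, \emph{Non-inner amenability of the Thompson groups $T$ and $V$}, J. Funct. Anal. 272 (2017).
\bibitem[HP]{HP} U. Haagerup and G. Picioroaga, \emph{New presentations of Thompson's groups and applications}, J. Operator Theory 66 (2011); arXiv:0812.0037.
\bibitem[IM]{IM} Y. Isono and A. Marrakchi, \emph{Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[JW1]{JW1} B. Jiang and W. Wu, \emph{Thompson's group factor and the von Neumann--Day problem}, arXiv:2612.20580.
\bibitem[JW2]{JW2} B. Jiang and W. Wu, \emph{Central sequences and McDuff decompositions of the Thompson group factor}, arXiv:2612.03653.
\bibitem[Jo1]{Jo1} P. Jolissaint, \emph{Central sequences in the factor associated with Thompson's group $F$}, Ann. Inst. Fourier 48 (1998).
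\bibitem[Jo2]{Jo2} P. Jolissaint, \emph{Operator algebras related to Thompson's group $F$}, J. Aust. Math. Soc. 79 (2005).
\bibitem[KL]{KL} S.-h. Kim and Y. Lodha, \emph{A note on the proof of nonamenability of $F$}, arXiv:2610.18360.
\bibitem[Mo]{Mo} J. T. Moore, \emph{Fast growth in the F\o lner function for Thompson's group $F$}, Groups Geom. Dyn. 7 (2013).
\bibitem[OAI]{OAI} OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint, September 2026, github.com/openai/math.
\bibitem[Oz]{Oz} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).
\bibitem[OP]{OP} N. Ozawa and S. Popa, \emph{Some prime factorization results for type $II_1$ factors}, Invent. Math. 156 (2004).
\bibitem[Pe]{Pe} J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. 175 (2009).
\bibitem[Po1]{Po1} S. Popa, \emph{Strong rigidity of $II_1$ factors arising from malleable actions of $w$-rigid groups I}, Invent. Math. 165 (2006).
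\bibitem[Po2]{Po2} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Sa]{Sa} S. Sakai, \emph{Asymptotically abelian $II_1$-factors}, Publ. Res. Inst. Math. Sci. 4 (1968).
\end{thebibliography}
\end{document}
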